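\documentclass[11pt]{amsart}
\usepackage{amssymb,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand\R{\mathbb R}
\newcommand\Gr{\mathcal G}
\newcommand\Vis{\mathrm V}
\newcommand\supp{\operatorname{supp}}
\newcommand\Int{\operatorname{int}}

\title{Harmonic embeddings of open Riemannian manifolds in codimension one}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Every smooth embedding of an open Riemannian manifold of dimension $n\ge3$ into $\R^N$, $N>n$, is isotopic to an embedding by harmonic functions. This includes hypersurfaces, and it determines, in positive codimension, the smallest Euclidean space in which a given manifold embeds harmonically. We also show that $\R^n$, $n\ge 3$, with an arbitrary Riemannian metric has a proper harmonic embedding into $\R^{n+1}$.

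\smallskip
\noindent{\bf Keywords.} Harmonic function, embedding, h-principle, Nikodym set.

\noindent{\bf Mathematics Subject Classification (2020).} 31C12, 53C43, 57R40.
\end{abstract}
\maketitle

\section{Introduction and main results}

A map from a Riemannian manifold to $\R^N$ is {\em harmonic} if its components are annihilated by the Laplace--Beltrami operator $\Delta$. In this paper metrics are smooth, and an {\em open} manifold is connected, noncompact and without boundary.

By a 1975 theorem of Greene and Wu \cite{GW}, an open Riemannian $n$-manifold has a proper harmonic embedding into $\R^{2n+1}$. Alarc\'on and L\'opez \cite{AL} lowered this to $\R^4$ for orientable surfaces, and pointed out that the optimal dimension is unknown. They also conjectured that the disc has no proper harmonic embedding into $\R^3$, so that in codimension one the metric would be an obstruction. The underlying question is whether harmonic functions ever need more room than smooth ones. For $n\ge 3$ we show that they do not, all the way down to hypersurfaces.

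\begin{theorem}\label{th:main}
Let $M$ be an open Riemannian manifold of dimension $n\ge3$, and let $N>n$. Every smooth embedding $M\to\R^N$ is isotopic to a harmonic embedding $F\colon M\to\R^N$.

Moreover, $F$ can be chosen together with a harmonic function $h$ such that $(F,h)\colon M\to\R^{N+1}$ is a proper embedding.
\end{theorem}

An {\em embedding} is an immersion which is a homeomorphism onto its image. An {\em isotopy} is a path of embeddings, continuous in the topology of smooth convergence on compact sets. Nothing is assumed about the topology of $M$ or its geometry at infinity. When $M$ is diffeomorphic to $\R^n$, properness needs no additional function.

\begin{theorem}\label{th:proper}
For $n\ge3$, the space $\R^n$ with any Riemannian metric admits a proper harmonic embedding into $\R^{n+1}$.
\end{theorem}

This applies to the Euclidean ball and to all Cartan--Hadamard manifolds. Hence the analogue of the conjecture in \cite{AL} fails for every metric on the $n$-ball, $n\ge3$.

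Open $n$-manifolds embed smoothly into $\R^{2n-1}$ (Hirsch \cite{Hi}). The product of $\R$ with a contractible open $n$-manifold, $n\ge4$, is diffeomorphic to $\R^{n+1}$ (Stallings \cite{St}). Theorem \ref{th:main} therefore has the following consequences.

\begin{corollary}
Let $M$ be an open Riemannian manifold of dimension $n\ge3$.
\begin{enumerate}[\rm (i)]
\item If $M$ is not diffeomorphic to a domain in $\R^n$, then its harmonic and smooth embedding dimensions coincide.
\item If $M$ is diffeomorphic to a domain in $\R^n$, or is contractible with $n\ge4$, then $M$ embeds harmonically into $\R^{n+1}$.
\item $M$ embeds harmonically into $\R^{2n-1}$, and properly harmonically into $\R^{2n}$.
\end{enumerate}
\end{corollary}

The proof starts from an observation which is also central in \cite{AL}: where some of the coordinates already give an embedding, the remaining one may be arbitrary. Suppose that the Laplacian of an embedding $F$ has the form $\sum f_iv_i$, with scalar {\em sources} $f_i$ and constant vectors $v_i$. By the duality argument of Lax \cite{La} and Malgrange \cite{Ma}, $f_i$ can be swept towards infinity through a thin pipe. Inside the pipe we lose all control of $F$, but only in the direction $v_i$. This does no harm if the lines parallel to $v_i$ through the image of the pipe meet nothing else. In codimension one, three difficulties arise.
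\begin{itemize}
\item Lines tend to meet a hypersurface again. We keep the image close to a complex of dimension $n-1$, as in Gromov's h-principle for open manifolds (see \cite{EM}).
\item Families of lines with different directions cross each other. We confine them to interlaced periodic arrays of thin cylinders, and redistribute the sources by a fixed point argument.
\item The lines used at one stage fill a set of positive volume, which could block those of later stages. We make this set transparent by the construction of Nikodym \cite{Ni} and Davies \cite{Da}.
\end{itemize}

Section \ref{sec:main} derives the first part of Theorem \ref{th:main} from Lemma \ref{le:main}, which is proved in Section \ref{sec:lemma}. The statements on properness are proved in Section \ref{sec:proper}.

\begin{remark}
The embedding $F$ in Theorem \ref{th:main} need not be proper, and we do not determine which manifolds have {\em proper} harmonic embeddings in codimension one. The cases $N=n$ and $n=2$ are not treated. The method relies on skew lines, so it says nothing about the Forster--Bell--Narasimhan conjecture on complex curves in $\mathbb C^2$ discussed in \cite{AL}.
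\end{remark}

\section{Preliminaries}

Throughout, $N>n\ge3$. A {\em region} is a compact, smoothly bounded, possibly empty submanifold of $M$ of codimension zero. It is {\em Runge} if its complement has no relatively compact component.

\subsection{Potentials}
For a smoothly bounded open set $\Omega\Subset M$, let $\Gr g$ be the solution of $\Delta u=g$ with zero boundary values. The operator $\Gr$ is symmetric on $L^2(\Omega)$ and compact from $L^{2n}(\Omega)$ to $C^1(\overline\Omega)$; see \cite[Chapters 7 and 9]{GT}. When $\Omega$ is a neighborhood of a given compact set, $\zeta\in C_c^\infty(\Omega)$ denotes a function equal to $1$ near that set.

\begin{lemma}\label{le:pole}
Let $D\subset T\Subset\Omega$ be nonempty open sets, with $T$ connected, and let $f\in C_c^\infty(T)$. There are $f_k\in C_c^\infty(D)$ such that $\Gr(f_k-f)\to0$ smoothly on compact subsets of $\Omega\setminus\overline T$.
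\end{lemma}

\begin{proof}
Let $\varphi\in L^2(\Omega\setminus\overline T)$ be orthogonal to $\Gr(C_c^\infty(D))$. Then $\Gr\varphi$ is harmonic on $T$ and zero on $D$. It vanishes on $T$ by unique continuation \cite{Ar}, so $\varphi\perp\Gr f$. This gives convergence in $L^2(\Omega\setminus\overline T)$, and interior estimates do the rest.
\end{proof}

\subsection{Transparent sets}
A set $E\subset\R^2$ is {\em transparent} if, for every $a\in\R^2$, there is a residual set of $b\in\R^2$ such that $a+tb\notin E$ for all $t\ne0$. Finite sets are transparent. The next lemma is a form of the Nikodym--Davies phenomenon. We include a proof because we need all base points $a$.

\begin{lemma}\label{le:nik}
There are open sets $U\subset\R^2$ of arbitrarily small area whose complement is transparent.
\end{lemma}

\begin{proof}
Fix $k\in\mathbb N$ and put $\eta=1/(3k)$, $R=k+1$. We first cover the square $[-\eta,\eta]^2$ by a compact family of lines of arbitrarily small slope, whose union has arbitrarily small area in the strip $2\eta\le x\le R$.

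Choose abscissas $R=\xi_1>\dots>\xi_m=2\eta$ with gaps at most $d$, and begin with the horizontal lines through the segment $\{\eta\}\times[-\eta,\eta]$. At step $l$, subdivide this segment further into very short intervals $I$. For each $I$, pick a point of abscissa $\xi_l$ on one of the current lines through $I$, and replace these lines by the pencil joining that point to $I$. The old lines through $I$ fill a convex strip or sector containing the new vertex, so the square remains covered.

After step $l$, the section of the union at abscissa $x$ is a finite union of intervals of total length at most
\[
2\eta\,|x-\xi_l|/(\xi_l-\eta)\le 2|x-\xi_l|.
\]
Each step moves the lines as little as we wish. So we can keep the slopes small and arrange that all final sections over $[2\eta,R]$ have length at most $3d$. As $d$ is arbitrary, the family exists.

Now let $J=\pm[1/k,k]$, and let $\mathcal W\subset\R^2$ be open and nonempty. Using a linear change of coordinates and countably many translates of the square, we get an open set of arbitrarily small area which contains, for every $a\in\R^2$, a segment $a+Jb$ with $b\in\mathcal W$. Let $U$ be the union of such sets, with small total area, over all $J$ and a countable basis of sets $\mathcal W$. For every $a$ and $J$, the set $\{b: a+Jb\subset U\}$ is then open and dense.
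\end{proof}

\subsection{Free lines}
Let $G\colon M\to\R^N$ be a bounded $C^1$ embedding. For compact $S\subset M$ and $v\in\R^N$, the {\em cylinder} over $S$ is
\[
[S]_v=G(S)+\R v .
\]
An {\em obstacle} $O$ is a finite union of sets $Q+\R v$ with $Q$ compact; $v=0$ is allowed. A {\em thickening} of $O$ replaces each $Q$ by a compact neighborhood. A line {\em clears} $O$ if it misses $O$ and is parallel to none of the nonzero vectors $v$. This survives small motions of the line and small thickenings. The disjointness of two sets $Q+\R v$ and $Q'+\R v'$ also survives small thickenings, as one sees by projecting along the span of $v,v'$.

\begin{definition}
Let $A,S\subset M$ be compact and let $L$ be a region.
\begin{enumerate}[\rm (a)]
\item $S$ is {\em $v$-exposed} if, for each $x\in S$, we have $v\notin dG(T_xM)$ and the line $G(x)+\R v$ meets $\overline{G(M)}$ only at $G(x)$.
\item A vector $w\neq0$ is {\em free} at $p\in\overline{G(M)}$ for $(A,O)$ if $p+\R w$ clears $O$, and every $x\in A$ with $G(x)\in p+\R w$ satisfies $G(x)=p$ and $w\notin dG(T_xM)$.
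\item $G$ satisfies $\Vis(L,A,O)$ if every point of $\overline{G(M\setminus L)}$ has a free vector for $(A,O)$.
\end{enumerate}
\end{definition}

Note that $\Vis(L,A,O)$ implies $\overline{G(M\setminus L)}\cap O=\varnothing$. Given a compact set $\mathcal N\subset M$, a {\em $\delta$-perturbation} of $G$ is a $C^1$ embedding $G'$ of an open set $M'\supset\mathcal N$ with $|G'-G|<\delta$ on $M'$ and $|dG'-dG|<\delta$ on $\mathcal N$. The definitions apply to $G'$ with $M'$ in place of $M$.

\begin{lemma}[Stability]\label{le:stab}
Let $\mathcal N$ be a compact neighborhood of $A$.
\begin{enumerate}[\rm (i)]
\item The free vectors at a point form an open set.
\item If $G$ satisfies $\Vis(L,A,O)$, then there are a compact neighborhood $A'$ of $A$, a thickening $O'$ of $O$ and $\delta>0$ such that all $\delta$-perturbations satisfy $\Vis(L,A',O')$.
\item If $A$ is $v$-exposed, then there are a compact neighborhood $A'$ of $A$ and $\delta>0$ such that $A'$ is $v$-exposed for all $\delta$-perturbations.
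\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that one of the assertions fails. By compactness, and since clearing an obstacle is a stable condition, we find $(1/k)$-perturbations $G_k$, points $p_k\to p$ in the closures of their images, points $x_k\to x\in A$ and vectors $w_k\to w$ with the following properties. We have $G_k(x_k)\in p_k+\R w_k$, and either $G_k(x_k)\ne p_k$ or $w_k$ is tangent to $G_k$ at $x_k$. In (i) and (ii), $w$ is free at $p$; in (iii), $w=v$.

In each case the hypothesis gives $G(x)=p$ and $w\notin dG(T_xM)$, which excludes tangency for large $k$. Since $G$ is an embedding, $p$ has positive distance from the image of the complement of any neighborhood of $x$. Hence $p_k=G_k(y_k)$ with $y_k\to x$ and $y_k\ne x_k$. The secants through $G_k(x_k)$ and $G_k(y_k)$ accumulate only at tangent lines, a contradiction.
\end{proof}

\begin{lemma}\label{le:add}
The property $\Vis(L,A,O)$ is preserved by the following operations.
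\begin{enumerate}[\rm (i)]
\item Adding to $A$ a compact set contained in finitely many submanifolds of dimension less than $n$.
\item Adding to $O$ a cylinder $[S]_v$, where $S\subset\Int L$ is compact and $v$-exposed, provided that either $S$ is a smooth path, or $q(G(S))$ is transparent for a linear surjection $q\colon\R^N\to\R^2$ with $q(v)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $p\in\overline{G(M\setminus L)}$. Its free vectors form a nonempty open set. In (ii) we have $p\notin[S]_v$, because $S$ is exposed and $p\notin G(\Int L)$. In (i), and in (ii) for a path, the line must avoid, away from $p$, a set of dimension at most $N-2$. Its direction must also avoid a proper linear subspace. This excludes a null set of vectors. In the transparent case it suffices to exclude a meagre set.
\end{proof}

\section{Proof of Theorem \ref{th:main}}\label{sec:main}

The induction carries the following data.

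\begin{definition}
Let $L$ be a Runge region, and let $K\subset\Int L$ and $C\subset\R^N$ be compact. A {\em state} over $(K,L,C)$ consists of a bounded smooth embedding $G\colon M\to\R^N$ and finitely many {\em channels}. The $i$-th channel consists of a unit vector $v_i$, compact sets $T_i\subset\Int L$ and $\Gamma_i\subset M\setminus K$, and smooth functions $W_i,f_i$ supported in $T_i$. With
\[
W=\sum W_iv_i,\qquad F_t=G+tW\quad(0\le t\le1),
\]
we require:
\begin{enumerate}[\rm (A)]
\item $\Delta F_1=\sum f_iv_i$ near $L$.
\item $T_i\cup\Gamma_i$ is $v_i$-exposed, and the cylinders $[T_i\cup\Gamma_i]_{v_i}$ are pairwise disjoint.
\item Every point of $\supp f_i$ is joined to $\partial L$ by a path in $\Gamma_i$, and $[\Gamma_i]_{v_i}\cap C=\varnothing$.
\item $\Vis(L,L,O)$ holds for $O=C\cup\bigcup_i[T_i]_{v_i}$.
\end{enumerate}
\end{definition}

By (A) and (C), $F_1$ is harmonic near $K$. By (B), every $F_t$ is an injective immersion, since on $T_i$ it agrees with $G$ modulo $v_i$. The set $C$ serves only to make the limit a homeomorphism onto its image. By Lemma \ref{le:stab}, conditions (B)--(D) survive small enlargements of $T_i$ and $\Gamma_i$, and $C^1$-small changes of $G$ supported in a fixed compact set.

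A state over $(K,L',C)$, $L\subset L'$, is a {\em successor} of the given one if $W'=W$ near $K$ and
\begin{equation}\label{eq:succ}
F_t'(x)\notin C\quad\text{for all } x\in\overline{M\setminus L}\cup\supp(W'-W),\ t\in[0,1].
\end{equation}
We say that a state {\em extends} to $L'$ if, for all $k$ and $\epsilon>0$, it has a successor over $(K,L',C)$ such that:
\begin{itemize}
\item $|G'-G|<\epsilon$ on $L$, and $G'(M)$ lies within $\epsilon$ of $G(M)$;
\item $G$ is joined to $G'$ by an isotopy which stays $\epsilon$-close to $G$ in $C^k(K)$.
\end{itemize}
Extensions can be composed. Indeed, \eqref{eq:succ} is an open condition on the compact set $L'$, so a sufficiently close successor of a successor is again a successor.

The main step enlarges $L$ along a part of its boundary.

\begin{lemma}\label{le:main}
Consider a state over $(K,L,C)$. Let $(z,s)\in\partial L\times[-1,2]$ be collar coordinates in which $L=\{s\le0\}$, and let $\varphi\colon\partial L\to[0,1]$ be smooth. Suppose that, for some linear surjection $\pi\colon\R^N\to\R^3$, the map $\pi\circ G|_{\partial L}$ has rank at least $2$ on $\supp\varphi$. Then the state extends to $L'=L\cup\{0\le s\le\varphi(z)\}$, with $z\mapsto G'(z,\varphi(z))$ as $C^1$-close to $G|_{\partial L}$ as desired.
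\end{lemma}

We postpone the proof and turn to two simpler operations. All three use the following preparation.

\subsection{Gates and pipes}\label{ss:pipes}
Let $\widehat\Gamma_i\subset M\setminus K$ be a compact neighborhood of $\Gamma_i$ so small that (B) and (C) still hold for it. Cover $\supp f_i$ by finitely many open balls, centered on $\supp f_i$, whose closures lie in $\Int\widehat\Gamma_i\cap\Int L$ and can be added to $T_i$. Follow a path in $\Gamma_i$ from each center to its first point $z\in\partial L$. We call $z$ a {\em gate}.

If $z'\in\Int L$ is close to $z$, this path can be changed into a smooth path in $\Int\widehat\Gamma_i\cap\Int L$ ending at $z'$. By Lemmas \ref{le:add}(ii) and \ref{le:stab}, a neighborhood of the closed ball and of the new path can be added to $T_i$. After this, the ball and $z'$ lie in a connected open set $T\Subset\Int(T_i\cap\widehat\Gamma_i)$, which we call a {\em pipe to} $z'$.

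\begin{lemma}\label{le:sweep}
Consider a state over $(K,L,C)$ and a compact set $K'$ with $K\subset K'\subset\Int L$. The state extends to $L$ by successors which are also states over $(K',L,C)$.
\end{lemma}

\begin{proof}
Choose each $z'$ so close to its gate that a closed ball $\overline D$ around $z'$, contained in the pipe, and a path from $z'$ to the gate lie in $\widehat\Gamma_i\setminus K'$. These balls and paths form the new $\Gamma_i$.

Split $f_i$ into summands $f$ supported in the pipes $T$, and fix $\Omega\supset L$. Take a cutoff $\xi$ supported in $T_i\cap\widehat\Gamma_i$ and equal to $1$ near $\overline T$. Lemma \ref{le:pole} gives $f'\in C_c^\infty(D)$ such that, for $w=\Gr(f'-f)$, the function $\zeta(1-\xi)w$ is as small as we wish in $C^k$. Add $\xi w$ to $W_i$ and $\zeta(1-\xi)w\,v_i$ to $G$. This replaces $f$ by $f'$ in (A). Conditions (B)--(D) hold by stability, and \eqref{eq:succ} follows from (D) and $[\widehat\Gamma_i]_{v_i}\cap C=\varnothing$.
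\end{proof}

Since $M$ is open, it has a Morse exhaustion function $\rho$ without local maxima. Its regular sublevel sets are Runge regions.

\begin{lemma}\label{le:level}
Let $r<r^+$ be regular values of $\rho$. Every state over $(K,L,C)$ with $L=\{\rho\le r\}$ extends to $L^+=\{\rho\le r^+\}$.
\end{lemma}

\begin{proof}
Take a smooth function $\mu\ge0$ vanishing exactly on $L$. The images of $L^+$ under the flow of $-\mu\nabla\rho$ decrease to a compact set $L\cup Y$. Here $Y$ is compact and lies in finitely many descending manifolds, all of dimension less than $n$.

By Lemmas \ref{le:add}(i) and \ref{le:stab}, $\Vis(L,A,O')$ holds for a neighborhood $A$ of $L\cup Y$, a thickening $O'$ of $O$, and all small perturbations of $G$. Replace $\Gamma_i$ by $\widehat\Gamma_i$, and prolong the path at each gate, within this set, to an endpoint outside $L\cup Y$.

The map $g=\Delta F_1-\sum f_iv_i$ vanishes near $L$, and $Y$ has measure zero. Fix $\Omega\supset L^+$. There is a cutoff $\theta$ equal to $1$ near $L\cup Y$ with $\|\theta g\|_{L^{2n}}$ arbitrarily small. Put $G'=G-\zeta\Gr(\theta g)$. The correction is $C^1$-small and harmonic on $L$, hence small in $C^k(K)$. Let $L'$ be an image of $L^+$ under the flow which lies in $A\cap\Int\{\theta=1\}$ and misses the chosen endpoints. We have extended the state to $L'$.

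The set $L^+\setminus\Int L'$ is a collar $\partial L'\times[0,1]$. As $n-1\ge2$, there are a partition of unity $\varphi_1,\dots,\varphi_m$ on $\partial L'$ and linear surjections $\pi_l\colon\R^N\to\R^3$ such that $\pi_l\circ G'|_{\partial L'}$ has rank at least $2$ on $\supp\varphi_l$. Apply Lemma \ref{le:main} to reach the regions $\{s\le\varphi_1+\dots+\varphi_l\}$ one after another. Its last assertion keeps the remaining rank conditions valid. The final region is $L^+$.
\end{proof}

\subsection{The induction}
Let $r_j\to\infty$, $j\ge0$, be increasing regular values with $r_0<\min\rho$. Put $L_j=\{\rho\le r_j\}$ and $K_j=L_{j-1}$, with $K_0=\varnothing$. Shrinking $\R^N$ radially into a ball, we isotope the given embedding to a bounded one. With no channels, it is a state over $(K_0,L_0,C_0)=(\varnothing,\varnothing,\varnothing)$.

Given a state over $(K_j,L_j,C_j)$, Lemmas \ref{le:level} and \ref{le:sweep} give a successor which is a state over $(K_{j+1},L_{j+1},C_j)$. Write $F^{j+1}_t=G^{j+1}+tW^{j+1}$ for its maps, and set
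\[
X=\{F^{j+1}_t(x): x\in K_{j+1},\ 0\le t\le1\}.
\]
By (B), $X$ misses the cylinders $[\Gamma_i]_{v_i}$, because $\Gamma_i\cap K_{j+1}=\varnothing$. It also misses the free lines in (D), because it lies in $G^{j+1}(K_{j+1})\cup\bigcup[T_i]_{v_i}$. By stability we can add a compact neighborhood of $X$ to $C_j$. Call the result $C_{j+1}$. This closes the induction.

The sequence $W^j$ is locally stationary. Choose the approximations so close that $G^j$ converges smoothly on compact sets, and that the limits $F_t=\lim F_t^j$ have the following properties for all $j$ and $t$:
\begin{itemize}
\item $F_t$ is an injective immersion on $K_j$, and $F_t(K_j)\subset\Int C_j$;
\item $F_t(M\setminus L_j)\cap\Int C_j=\varnothing$.
\end{itemize}
The second property comes from \eqref{eq:succ}, since each later state can be kept a successor of the $j$-th one. Together they show that every $F_t$ is an embedding. The map $F=F_1$ is harmonic. The isotopies from $G^j$ to $G^{j+1}$ concatenate to an isotopy ending at $F_0$, and $t\mapsto F_t$ continues it to $F$.

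Granted Lemma \ref{le:main}, this proves the first assertion of Theorem \ref{th:main}.

\section{Proof of Lemma \ref{le:main}}\label{sec:lemma}

We first show how an arbitrary Laplacian can be moved into disjoint, transparent bundles of lines. Fix a linear surjection $\pi\colon\R^N\to\R^3$. If $\pi(v)\ne0$, let $q_v\colon\R^N\to\R^2$ be $\pi$ followed by the orthogonal projection onto $\pi(v)^\perp\cong\R^2$. Call $v$ {\em rational} if $\pi(v)$ is a nonzero multiple of an integer vector.

\begin{lemma}\label{le:absorb}
Let $G,g\colon M\to\R^N$ be smooth, let $L'\subset\Omega$ be compact with boundary of measure zero, and let $\Lambda\subset\R^3$ be a finite union of lines. Consider finitely many open sets $V_\alpha\Subset M$ and rational vectors $v_\alpha$, and write $q_\alpha=q_{v_\alpha}$. Assume that $q_\alpha\circ G$ is a submersion near $\overline V_\alpha$, and that $\{v_\alpha: x\in V_\alpha\}$ spans $\R^N$ for every $x\in L'\cap\supp g$.

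For every $\epsilon>0$ there are $u\in C^1_c(\Omega,\R^N)$ with $\|u\|_{C^1}\le\epsilon$, compact sets $\Sigma_\alpha\subset V_\alpha\cap\Int L'\cap\supp g$, bounded functions $f_\alpha$ vanishing off $\Sigma_\alpha$, and finite unions $\mathcal D_\alpha\subset\R^2$ of disjoint closed discs of radius less than $\epsilon$, such that:
\begin{enumerate}[\rm (i)]
\item $\Delta u+g=\sum f_\alpha v_\alpha$ near $L'$.
\item The sets $q_\alpha^{-1}(\mathcal D_\alpha)$ are pairwise disjoint and miss $\pi^{-1}(\Lambda)$.
\item The set $q_\alpha((G+u)(\Sigma_\alpha))$ is transparent, meets every disc of $\mathcal D_\alpha$, and lies in the concentric discs of one third the radius.
\item Given neighborhoods of the $\Sigma_\alpha$, the map $u$ is a $C^1$-limit of maps in $C^\infty_c(\Omega,\R^N)$ which satisfy {\rm (i)} with smooth $f_\alpha$ supported in these neighborhoods.
\end{enumerate}
\end{lemma}

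\begin{proof}
Decrease $\epsilon$ so that the maps $q_\alpha\circ(G+u)$, $\|u\|_{C^1}\le\epsilon$, are uniformly submersive near $\overline V_\alpha$. The push-forwards of the volume of $V_\alpha$ under these maps then have uniformly bounded densities and supports.

Choose cutoffs $\theta$, equal to $1$ near $L'$, and $\beta$, supported in $\Int L'$, with $\|\zeta\Gr((\theta-\beta)g)\|_{C^1}<\epsilon/3$. By a partition of unity,
\[
\beta g=\sum g_\alpha v_\alpha,
\]
where $g_\alpha$ is smooth and has compact support in $V_\alpha\cap\Int L'\cap\supp g$.

In the torus $\R^3/\mathbb Z^3$ choose pairwise disjoint closed geodesics with directions $\pi(v_\alpha)$; generic translates will do. Take disjoint closed round tubes about them, lift these to $\R^3$, and scale by $\tau>0$. The $\alpha$-th array of solid cylinders projects to a periodic array of discs in $\R^2$. Let $\chi_\alpha^\tau$ be the indicator function of the concentric closed discs of one third the radius, divided by its mean value. It is bounded independently of $\tau$, and tends weakly to $1$ as $\tau\to0$.

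Take $U$ as in Lemma \ref{le:nik}. Define $e_\alpha$ by setting $\chi_\alpha^\tau$ equal to zero on $U$ and on the discs whose solid cylinders meet $\Lambda$. In a bounded set, these discs have total area $O(\tau)$. Consider
\[
\Psi(u)=\zeta\Gr\Big(\sum g_\alpha\cdot\big(e_\alpha\circ q_\alpha\circ(G+u)\big)\,v_\alpha-\theta g\Big).
\]
The argument of $\Gr$ is bounded by a constant $R$ independent of $u,\tau,U$. The set
\[
\mathcal K=\{u=\zeta\Gr b:\ \|b\|_{L^\infty}\le R,\ \|u\|_{C^1}\le\epsilon\}
\]
is convex and compact in $C^1$. The map $\Psi$ is continuous on $\mathcal K$: approximate $e_\alpha$ in $L^{2n}_{\rm loc}$ by continuous functions and use the bound on the densities.

We claim that $\Psi(\mathcal K)\subset\mathcal K$ if $\tau$ and the area $|U|$ are small. Write $y_\alpha=q_\alpha\circ(G+u)$. The argument of $\Gr$ equals
\[
(\beta-\theta)g+\sum g_\alpha\,(e_\alpha-\chi_\alpha^\tau)(y_\alpha)\,v_\alpha+\sum g_\alpha\,(\chi_\alpha^\tau-1)(y_\alpha)\,v_\alpha .
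\]
The first term contributes less than $\epsilon/3$. The second has $L^{2n}$-norm $O((|U|+\tau)^{1/2n})$. For the third, let $\tau_k\to0$ and let $u_k$ converge in $\mathcal K$. Test against a continuous function and change variables in local charts whose first two coordinates are $q_\alpha\circ(G+u_k)$. We obtain integrals of $\chi_\alpha^{\tau_k}-1$ against uniformly convergent continuous functions with bounded supports, and these tend to zero. So the third term tends weakly to zero in $L^{2n}$. Since $\Gr$ and $\mathcal K$ are compact, its contribution tends to zero in $C^1$, uniformly on $\mathcal K$. This proves the claim.

Schauder's theorem gives a fixed point $u$. Put $f_\alpha=g_\alpha\,e_\alpha(y_\alpha)$ and $\Sigma_\alpha=\supp g_\alpha\cap y_\alpha^{-1}(\{e_\alpha\ne0\})$; note that $\{e_\alpha\ne0\}$ is closed. Let $\mathcal D_\alpha$ consist of the discs which meet $y_\alpha(\Sigma_\alpha)$. Then (i)--(iii) hold. Mollifying the $f_\alpha$ in $u=\zeta\Gr(\sum f_\alpha v_\alpha-\theta g)$ gives (iv).
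\end{proof}

We now prove Lemma \ref{le:main}. Put $B=\supp\varphi\subset\partial L$.

\subsubsection*{Step 1: Straightening the old exits}
Choose $\widehat\Gamma_i$ and gates as in Subsection \ref{ss:pipes}. At a gate $z$ of the $i$-th channel, the space $dG(T_z\partial L)\oplus\R v_i$ has dimension $n\ge3$. After a small generic change of $\pi$, we may therefore assume that $\pi(v_i)\ne0$ and that $q_{v_i}\circ G|_{\partial L}$ is a submersion at every such gate.

The fiber of $q_{v_i}\circ G$ through $z$ is then transverse to $\partial L$. Choose in it a short arc $\gamma\subset\Int\widehat\Gamma_i$ from a point $z'\in\Int L$ to a point outside $L$, and build a pipe to $z'$. The set $\pi([\gamma]_{v_i})$ is a line. Let $\Lambda$ be the union of these lines. From now on $O$ is the obstacle in (D) for the enlarged sets $T_i$.

\subsubsection*{Step 2: Margins}
By Lemma \ref{le:stab}, $G$ satisfies $\Vis(L,A_1,O_1)$ for a compact neighborhood $A_1$ of $L$ and a thickening $O_1$ of $O$. Apply the lemma again with $\mathcal N=A_1$. We get a compact neighborhood $A_2\subset\Int A_1$ of $L$, a thickening $O_2\subset O_1$ of $O$, and $\delta>0$, as small as we wish, such that every $\delta$-perturbation has these properties:
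\begin{enumerate}[\rm (P1)]
\item $\Vis(L,A_2,O_2)$ holds, and $[T_i]_{v_i}\subset O_2$.
\item The sets $T_i\cup(\widehat\Gamma_i\cap A_2)$ satisfy (B), and $[\widehat\Gamma_i\cap A_2]_{v_i}\cap C=\varnothing$.
\end{enumerate}

\subsubsection*{Step 3: Boxes}
Let $z\in B$. The free vectors at $G(z)$ for $(A_1,O_1)$ form a nonempty open set. By the rank hypothesis, it contains $N$ linearly independent rational unit vectors $v$ for which $q_v\circ G|_{\partial L}$ is a submersion at $z$. For each of them choose affine coordinates
\[
(y,a,b,t)\in\R^2\times\R^{n-2}\times\R^{N-n-1}\times\R
\]
centered at $G(z)$, such that $y=q_v+{\rm const}$, $\partial_t=v$, and $(y,a)\circ G$ is a chart near $z$. For suitable small numbers $c\gg c_3\gg c_2\gg c_1>0$, the {\em box}
\[
Z=\{|y|\le c_1,\ |a|\le c_2,\ |b|\le c_3\}
\]
has the following properties.
\begin{enumerate}[\rm (Z1)]
\item $Z\cap O_1=\varnothing$, and the cross-section of $Z$ has diameter less than $\delta/2$.
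\item $\overline{G(M)}\cap Z\cap\{|t|\le2c\}$ is a graph over $\{|y|\le c_1,|a|\le c_2\}$, which we call the {\em sheet}. It lies in $\{|b|<c_3/2,\ |t|<c\}$ and in $G(\Int A_2\setminus K)$, and it contains $G(A_1)\cap Z$.
\item For some $a_0$ with $|a_0|<c_2/2$, the part of the sheet where $a=a_0$ misses $G(L)$.
\end{enumerate}
Property (Z2) holds because $G$ is an embedding and $v$ is free. Property (Z3) holds because the fiber $y=0$ is transverse to $\partial L$. We identify the sheet with its preimage in $M$, and let $V$ be its open part $|y|<c_1/2$, $|a|<c_2/2$.

By compactness there are finitely many boxes $Z_\alpha$, with data $v_\alpha,V_\alpha$, such that $\{v_\alpha:x\in V_\alpha\}$ spans $\R^N$ for all $x$ in a neighborhood $\mathcal U$ of $B$.

\subsubsection*{Step 4: Compressing the new layer}
For small $\sigma>0$, let $\kappa$ be an increasing diffeomorphism of $[-1,2]$ which is the identity near $[-1,0]\cup\{2\}$, with $\kappa'\le1$ on $[0,1]$ and $\kappa'\le\sigma$ on $[\sigma,1]$. Then $\psi(z,s)=(z,\kappa(s))$ extends by the identity to a diffeomorphism of $M$. Since $d\varphi=0$ wherever $\varphi=0$, we have
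\begin{equation}\label{eq:thin}
\|\kappa\circ\varphi\|_{C^1}\to0\quad\text{as }\sigma\to0.
\end{equation}
Take $\sigma$ so small that $\psi(L')\subset\Int A_2$ and $\psi(L')\setminus L\subset\mathcal U$, and that $\psi(L')$ misses the outer endpoints of the arcs $\gamma$ and the sets in (Z3).

We now replace $L'$ and the metric by their images under $\psi$, keeping $G$. Nothing changes near $L$. It suffices to construct a successor for the new data, because its pull-back by $\psi$ is a successor for the original ones.

\subsubsection*{Step 5: Absorbing the Laplacian}
The map $g=\Delta F_1-\sum f_iv_i$ vanishes near $L$. Apply Lemma \ref{le:absorb} with $L'\subset\Omega\Subset\Int A_2$ and put $G_1=G+u$. Take $\epsilon<\delta/2$ so small that the following hold.
\begin{itemize}
\item The maps $G+tu$, $0\le t\le1$, are embeddings.
\item Properties (Z2) and (Z3) hold for $G_1$, with $L'$ in place of $L$.
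\item The discs of $\mathcal D_\alpha$ lie in $\{|y|<c_1\}$, and $|a|<2c_2/3$ on $G_1(\Sigma_\alpha)$.
\item Each $\gamma$ is close to an arc $\gamma_1\subset\widehat\Gamma_i$ which starts in the same pipe, ends outside $L'$, and satisfies $\pi(G_1(\gamma_1)+\R v_i)\subset\Lambda$.
\end{itemize}
The last point follows from the implicit function theorem. Note that $u$ is harmonic near $L$, so it is also small in $C^k(K)$.

\subsubsection*{Step 6: Clearing the new cylinders}
Distant parts of $G_1(M)$ may still cross the boxes. For each disc $D$ of $\mathcal D_\alpha$ let
\[
Q=D\times\{|a|\le c_2\}\times\{|b|\le c_3\},
\]
and let $Q'$ be the concentric copy scaled by $2/3$. By Lemma \ref{le:absorb}(ii), all the sets $Q\times\R$ are pairwise disjoint and miss $\pi^{-1}(\Lambda)$. By (Z1) they miss $O_1$.

Choose a regular value $o\in\Int Q'$ of $(y,a,b)\circ G$. Let $E\subset M\setminus A_1$ be the set of points which $G_1$ maps into one of the sets $\{o\}\times\{|t|\ge2c\}$. It is closed and discrete, and it is empty if $N>n+1$. Pushing radially away from $o$ gives an isotopy of embeddings $\R^{N-1}\setminus\{o\}\to\R^{N-1}$. It starts at the inclusion, is stationary outside a compact subset of $\Int Q$, and ends at an embedding whose image misses a neighborhood of $Q'$.

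Apply this isotopy, keeping $t$ fixed, to the part of $G_1(M\setminus E)$ in $Q\times\{|t|>2c\}$. Do so for every $Q$. By (Z2) the result is an embedding $G_2$ of $M\setminus E$, equal to $G_1$ near $A_1$. By (Z1) it is a $\delta$-perturbation of $G$. The closure of its image meets $Q'\times\R$ only in the sheet.

\subsubsection*{Step 7: The new state}
Cylinders now refer to $G_2$. For an old channel, keep $T_i,W_i,f_i$, and let $\Gamma_i$ be the union of the closed pipes and the sets $\gamma_1\cap L'$. By (P2) these channels satisfy (B) and (C) on $L'$. Their cylinders lie in $O_2\cup\pi^{-1}(\Lambda)$, so they miss all the sets $Q\times\R$.

For each $\alpha$, let $S_\alpha\subset M$ be the part of the sheet lying in the corresponding sets $Q'\times\R$, and put $\Gamma_\alpha=S_\alpha\cap L'$. By Step 6, $S_\alpha$ is $v_\alpha$-exposed, and its cylinder misses $C$ and the cylinders of all other channels. The set $\Sigma_\alpha$ lies in the interior of $\Gamma_\alpha$. Keeping $y$ fixed and moving $a$ to $a_0$ joins every point of $\Gamma_\alpha$ to $\partial L'$ within $\Gamma_\alpha$.

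By (P1), $G_2$ satisfies $\Vis(L',L',O_2)$. By Lemmas \ref{le:absorb}(iii) and \ref{le:add}(ii) we may add the cylinders $[\Sigma_\alpha]_{v_\alpha}$ to the obstacle. By stability we may then add $[T_\alpha]_{v_\alpha}$, for small compact neighborhoods $T_\alpha\subset\Int\Gamma_\alpha\setminus L$ of $\Sigma_\alpha$. Use Lemma \ref{le:absorb}(iv) to make $u$ and $f_\alpha$ smooth, with $\supp f_\alpha\subset T_\alpha$, by a change so small that all these properties persist. Put $W_\alpha=0$. Conditions (A)--(D) now hold on the manifold $M\setminus E$.

It remains to dispose of $E$. Since $L'$ is Runge, the points of $E$ are the origins of a locally finite family of disjoint rays in $M\setminus L'$, properly embedded in $M$. Pushing inwards along thin neighborhoods of the rays isotopes the identity of $M$ to an embedding $\chi\colon M\to M\setminus E$, without moving a neighborhood of $L'$. Put $G'=G_2\circ\chi$. This only shrinks the image outside $L'$, so we have a state over $(K,L',C)$.

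We have $W'=W$, and \eqref{eq:succ} follows from (P1). The isotopy to the final map is obtained by performing in turn the compression $\psi$, the addition of $u$, the isotopy to $\chi$, and the radial pushes. Only the addition of $u$ affects $L$. The last assertion of the lemma follows from \eqref{eq:thin} and the smallness of $u$. This proves Lemma \ref{le:main}.\qed

\section{Proper embeddings}\label{sec:proper}

\subsection{The second assertion of Theorem \ref{th:main}}
Add to a state a smooth function $H$ on $M$ and numbers $\lambda_i\in\{0,1\}$ such that
\[
\Delta\Big(H+\sum W_i\lambda_i\Big)=\sum f_i\lambda_i\quad\text{near }L.
\]
Start with $H=\rho$. In Lemmas \ref{le:sweep}, \ref{le:level} and \ref{le:absorb}, apply the corrections to $(G,H)$, using the vectors $(v_i,\lambda_i)$. The maps $q_\alpha$ ignore the last coordinate. In Step 3, give the $N$ boxes at $z$ the value $\lambda=0$, and use one of them a second time with $\lambda=1$. The vectors $(v_\alpha,\lambda_\alpha)$ then span $\R^{N+1}$, and the proof of Lemma \ref{le:absorb} is unchanged. In Step 4, transport $H$ together with the metric. Leave it untouched by the radial pushes and by $\chi$.

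In this way $H$ receives only arbitrarily small corrections. In the limit we obtain a harmonic function $h$ with $|h-\rho|\le1+|F-F_0|$, since the $W_i$ have disjoint supports. The map $F_0$ is bounded. Hence $|F|+|h|\ge\rho-{\rm const}$, and $(F,h)$ is proper.\qed

\subsection{Proof of Theorem \ref{th:proper}}
Here no compression is needed, and half-planes take the place of free lines. Write $x=(x_1,x')\in\R\times\R^{n-1}=M$. Let $e_1$ be the first basis vector, and let $\pi(x_1,\dots,x_{n+1})=(x_2,x_3,x_{n+1})$. Set
\[
\ell_\pm(x)=\pm x_1+|x'|,\qquad L_j=\{\ell_+\le j,\ \ell_-\le j\}.
\]
We use maps $G(x)=(x,0)+u(x)$, where $u$ has compact support and Euclidean $C^1$-norm less than $1/10$. A vector $v=(\bar v,1)$ is {\em steep} if $|\bar v|<1/10$. For such $v$, let $P_v\colon\R^{n+1}\to\R^n$ be the projection along $v$. Then $P_v\circ G$ is a diffeomorphism close to the identity, so every compact set is $v$-exposed. The half-plane
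\[
\Pi_\pm(x,v)=G(x)+\R v\pm[0,\infty)e_1
\]
meets $G(M)$ in the image of a ray issuing from $x$. Along this ray $q_v\circ G$ is constant, $\ell_\pm$ increases to infinity, and $\ell_\mp$ decreases.

Let $O$ be an obstacle with steep directions $v_1,\dots,v_m$. We say that $\Pi_\pm(x,w)$ {\em clears} $O$ if it misses $O$ and $e_1,w,v_i$ are linearly independent for each $i$. This is an open condition. Consider the property
\begin{itemize}
\item[$(\ast_j)$] for each sign and each $x$ with $\ell_\pm(x)\ge j$, there is a steep $w$ such that $\Pi_\pm(x,w)$ clears $O$.
\end{itemize}

\begin{lemma}\label{le:half}
Property $(\ast_j)$ survives small thickenings of $O$ and small changes of $G$. It also survives adding $[S]_v$ to $O$, if $v$ is steep, $S\subset\Int L_j$ is compact, and $q_v(G(S))$ is transparent.
\end{lemma}

\begin{proof}
For $x$ in a compact set, the first assertion follows from openness. We show that for distant $x$ the property is automatic, uniformly over all $G$ and all obstacles contained in $\bigcup_i(\mathbb B+\R v_i)$, where $\mathbb B$ is a fixed ball.

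Choose steep $w_0,\dots,w_m$ such that, for each $i$, the vectors $(\bar w_k-\bar v_i)'\in\R^{n-1}$ are nonzero and pairwise nonparallel. If $\Pi_\pm(x,w_k)$ meets $\mathbb B+\R v_i$, then
\[
x+t(\bar w_k-\bar v_i)\pm se_1=O(1)\quad\text{for some }t\in\R,\ s\ge0.
\]
If $|x'|$ is large, this happens for at most one $k$ for each $i$, so some $w_k$ works. If $|x'|$ is bounded, the relation bounds $t$ and hence bounds $\pm x_1$ from above. Together with $\ell_\pm(x)\ge j$, it bounds $x$. This proves the first assertion.

For the second, fix $x$ with $\ell_\pm(x)\ge j$. Since $q_v(e_1)=0$, transparency shows that, for a residual set of $w$, the half-plane $\Pi_\pm(x,w)$ can meet $[S]_v$ only on $G(x)\pm[0,\infty)e_1$. Projecting this half-line along $v$ to $G(M)$ gives a ray on which $\ell_\pm\ge j$. That ray misses $S$.
\end{proof}

We construct, for $j\ge-1$, maps $F^j=G+\sum W_iv_i$ with steep $v_i$, and with $W_i,f_i$ supported in compact sets $T_i\subset\Int L_j$, such that:
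\begin{enumerate}[\rm (a)]
\item $\Delta F^j=\sum f_iv_i$ near $L_j$.
\item Each $f_i$ is a finite sum of functions supported in open balls $D\subset T_i$. Each ball comes with a sign such that $\ell_\pm>j-1$ on $\overline D$, and with a half-plane $\Pi_\pm(x,v_i)$ for some $x\in D$.
\item The unions of $[T_i]_{v_i}$ with the half-planes of the $i$-th channel are pairwise disjoint.
\item $(\ast_j)$ holds for $O=\bigcup[T_i]_{v_i}$.
\end{enumerate}
When $G$ changes slightly we keep the half-planes fixed in $\R^{n+1}$; then (b)--(d) persist. For $j=-1$ take $G(x)=(x,0)$ and no channels.

Given $F^j$, put $g=\Delta F^j-\sum f_iv_i$. Each $x\in L_{j+1}\cap\supp g$ has $\ell_\pm(x)>j$ for some sign. By (d) there are $n+1$ independent steep rational vectors $v$ for which $\Pi_\pm(x,v)$ clears $O$. Both conditions hold on a compact neighborhood of $x$, and survive small changes of $G$. Take a finite cover by interiors $V_\alpha$ of such neighborhoods, with their signs and vectors $v_\alpha$. Apply Lemma \ref{le:absorb} to $L'=L_{j+1}$, with $\Lambda$ the image under $\pi$ of the old half-planes, and replace $G$ by $G+u$.

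Follow the ray of each old half-plane up to the point where $\ell_\pm=j+\frac12$. This segment lies in $\Int L_{j+1}\setminus L_{j-1}$, and $q_{v_i}\circ G$ is constant on it. By Lemma \ref{le:half}, $(\ast_{j+1})$ holds after adding to $O$ the cylinders over these segments and over the $\Sigma_\alpha$. It then holds with small compact neighborhoods of these sets. Add the neighborhoods of the segments to $T_i$, and let $T_\alpha\subset V_\alpha\cap\Int L_{j+1}$ be the neighborhood of $\Sigma_\alpha$.

Smooth the $f_\alpha$ by Lemma \ref{le:absorb}(iv), split them among small balls in $T_\alpha$, and attach to each ball the half-plane of its center. Put $W_\alpha=0$. The new cylinders and half-planes lie in $q_\alpha^{-1}(\mathcal D_\alpha)$ and miss the old obstacle. So (c) follows from Lemma \ref{le:absorb}(ii), if the neighborhoods are small.

Finally, as in Lemma \ref{le:sweep}, sweep each old source along its segment into a small ball around the endpoint, and shorten its half-plane accordingly. This gives $F^{j+1}$ satisfying (a)--(d), as close to $F^j$ in $C^1(L_{j-1})$ as we wish.

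By (c), each $F^j$ is an injective immersion. By (a) and (b), it is harmonic near $L_{j-1}$. With sufficiently close approximations, the limit $F$ is a harmonic injective immersion. Every $F^j(x)$ lies on a steep line through a point within $1/10$ of $(x,0)$, so $|F(x)|\ge|x|/2-1$. Hence $F$ is a proper embedding.\qed

\end{document}
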